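\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}

\begin{document}
\title{Sharp forward and reverse R\'enyi entropy power inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first show that Li's exponent in the R\'enyi entropy power inequality (EPI) can be lowered in every dimension $n$, and we find the optimal exponent up to an error $o(1/n)$. It follows that Li's exponent is the best dimension-free one. We then prove the reverse R\'enyi EPI of every order $p$ for symmetric log-concave random vectors. The case $p=1$ is the entropic Busemann conjecture of Ball, Nayar and Tkocz. The extension to $\kappa$-concave vectors, conjectured by Madiman, Melbourne and Xu, holds for all orders if and only if $\kappa\geq0$, and for a given finite $p\geq2$ if and only if $\kappa\geq-1$. As a consequence, all $p$-th cross-section bodies of a symmetric convex body are convex.
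\end{abstract}

\section{Introduction}

For a random vector $X$ with density $f$ on $\R^n$, the R\'enyi entropy and entropy power of order $p$ are
$$
h_p(X)=\frac{1}{1-p}\log\int_{\R^n}f(x)^pdx,\qquad N_p(X)=e^{2h_p(X)/n}.
$$
The orders $p=0,1,\infty$ are understood as limits, so that $h_1(X)=-\int f\log f$ is the Shannon entropy. The EPI of Shannon and Stam says that $N_1$ is superadditive on independent summands. For $p>1$ this remains true up to a constant factor \cite{BC15,RS16}. Bobkov and Marsiglietti \cite{BM17} traded the factor for an exponent, proving that independent $X,Y$ satisfy
\begin{align}\label{eq:epi}
N_p^\alpha(X+Y)\geq N_p^\alpha(X)+N_p^\alpha(Y)
\end{align}
with $\alpha=(p+1)/2$. The inequality gets stronger as $\alpha$ decreases. The smallest exponent known to us is that of Li \cite{Li18},
\begin{align}\label{eq:li}
\alpha(p)=\left(1+\frac{p+1}{p-1}\log_2\frac{p+1}{2p}+\frac{\log_2p}{p-1}\right)^{-1};
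\end{align}
see Rioul \cite{Rio18} for another proof. We will show that the optimal exponent $\alpha_n(p)$ in $\R^n$ is always strictly smaller, and that $1/\alpha_n(p)=1/\alpha(p)+(\log_2(\beta_pn)+o(1))/n$ with an explicit constant $\beta_p$.

In the opposite direction, it has been conjectured that
\begin{align}\label{eq:rev}
N_p^{1/2}(X+Y)\leq N_p^{1/2}(X)+N_p^{1/2}(Y)
\end{align}
whenever $(X,Y)$ is a symmetric random vector in $\R^2$ whose law is suitably concave. No independence is assumed. Ball, Nayar and Tkocz \cite{BNT16} proposed this for $p=1$ and log-concave vectors, and proved it with $1/10$ in place of $1/2$. They also noted that no exponent above $1/2$ is possible. Madiman, Melbourne and Xu \cite{MMX17} extended the conjecture to R\'enyi entropies and $\kappa$-concave vectors. The case $p=\infty$ is Busemann's theorem \cite{Bus49} in its functional forms \cite{Ball88,CFPP15}. Li \cite{Li18} settled $p=0$ and, for log-concave vectors, $p=2$, and linked the problem to a conjecture of Gardner and Giannopoulos \cite{GG99} on cross-section bodies. Other known log-concave cases concern special pairs: identically distributed $X,Y$ for $p=1$ \cite{CZ94}, and weighted differences of independent copies for $p\geq1$ \cite{HZZZ26}. See \cite{FL25} for a recent account. We will prove \eqref{eq:rev} for all symmetric log-concave vectors and all $p$, and show that this statement extends to no $\kappa<0$.

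Section \ref{sec:forward} treats the exponent in \eqref{eq:epi}. Section \ref{sec:reverse}, which can be read independently, contains the proof of \eqref{eq:rev} and the counterexamples. The consequences for cross-section bodies are drawn in Section \ref{sec:bodies}.

\section{R\'enyi EPI}\label{sec:forward}

Fix $p>1$, and let primes denote H\"older conjugates. Let $\alpha_n(p)$ be the infimum of all $\alpha>0$ such that \eqref{eq:epi} holds for all independent $X,Y$ with densities $f,g\in L^p(\R^n)$. For $0<\lambda<1$, put $H(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$ and
$$
\delta_n(\lambda)=\inf_{X,Y}\{h_p(X+Y)-\lambda h_p(X)-(1-\lambda)h_p(Y)\}
=-p'\log\sup_{f,g}\frac{\|f*g\|_p}{\|f\|_p^\lambda\|g\|_p^{1-\lambda}}.
$$
We have $\log(s+t)=\max_\lambda\{\lambda\log s+(1-\lambda)\log t+H(\lambda)\}$, with the maximum at $\lambda=s/(s+t)$. Therefore
\begin{align}\label{eq:linear}
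\frac1{\alpha_n(p)}=\inf_{0<\lambda<1}\frac{2\delta_n(\lambda)}{nH(\lambda)}.
\end{align}

We recall Li's argument. Define $q,r\in(1,p)$ by $q'=p'/\lambda$ and $r'=p'/(1-\lambda)$. The sharp Young inequality \cite{Bec75,BL76} reads
$$
\|f*g\|_p\leq K(\lambda)^n\|f\|_q\|g\|_r,\qquad K(\lambda)^2=\frac{c_qc_r}{c_p},\quad c_s=s^{1/s}(s')^{-1/s'},
$$
and its only non-zero extremizers are Gaussian \cite[Theorem 4.2]{LL01}. Together with H\"older's inequality $\|f\|_q\leq\|f\|_1^{1-\lambda}\|f\|_p^\lambda$, it gives
\begin{align}\label{eq:D}
2\delta_n(\lambda)\geq nD(\lambda),\qquad D(\lambda)=-2p'\log K(\lambda).
\end{align}
As computed in \cite[Section 2]{Li18}, the ratio
$$
\frac{D''(\lambda)}{H''(\lambda)}=1-(2p'-1)\left(1+\frac{p'(p'-1)}{\lambda(1-\lambda)}\right)^{-1}
$$
is strictly decreasing on $(0,1/2]$. Both $D$ and $H$ vanish at $0$ and are symmetric about $1/2$. So $D/H$ is strictly decreasing there too, by two applications of the monotone form of l'H\^opital's rule. Its minimum is $D(1/2)/\log2=1/\alpha(p)$.

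To do better, we decompose $f$ and $g$ into level sets and apply a sharp estimate to balls. That balls of high dimension give the exponential order of Young's constant goes back to Brascamp and Lieb \cite{BL76}. We need the exact prefactor.

\begin{lem}\label{lem:level}
Let $f\in L^1\cap L^p$ be non-negative, and let $\mu_f(t)=|\{f>t\}|$. Then
$$
\int_0^\infty\mu_f^{1/q}dt\leq M(\lambda)\|f\|_1^{1-\lambda}\|f\|_p^\lambda,\qquad
M(\lambda)=\Big(\frac{p+1}p\Big)^{1/q}\Big(\int_0^\infty(1+t^{p-1})^{1-q'}dt\Big)^{1/q'}.
$$
For $\lambda=1/2$, equality holds when $\mu_f(t)=(1+t^{p-1})^{-2p'}$.
\end{lem}

\begin{proof}
Multiplying $f$ by a constant, we may assume $\|f\|_1=\|f\|_p^p$. Then $\int(1+t^{p-1})\mu_f\,dt=(1+1/p)\|f\|_1$, and the claim is H\"older's inequality. The given $\mu_f$ is the equality case of H\"older's inequality. It also satisfies the normalization, because $(1-pt^{p-1})\mu_f(t)$ is the derivative of $t(1+t^{p-1})^{1-2p'}$.
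\end{proof}

Let $B_a$ be the centered ball of radius $a$ in $\R^n$. Write $\omega_n=|B_1|$, $k_{a,b}=1_{B_a}*1_{B_b}$, and
$$
\gamma_n=\Big(\frac{2p}{\pi n}\Big)^{1/2}\Big(\frac{\pi pn}{p+1}\Big)^{1/(2p)},\quad
s_*=\frac2{\sqrt{p+1}},\quad E_n=\{x:|\log(|x|/s_*)|\leq n^{-1/3}\}.
$$

\begin{lem}\label{lem:balls}
The following hold as $n\to\infty$.
\begin{enumerate}
\item If $\lambda=\lambda_n\to1/2$, then $\|k_{a,b}\|_p\leq(1+o(1))\gamma_nK(\lambda)^n|B_a|^{1/q}|B_b|^{1/r}$, uniformly in $a,b>0$.
\item If $\lambda=1/2$, then $\|k_{1,1}1_{E_n}\|_p\sim\gamma_nK(1/2)^n\omega_n^{2/q}$. Moreover, if $a^n=\xi$ and $b^n=\eta$ are fixed, then $k_{a,b}\sim(\xi\eta)^{1/q}k_{1,1}$ uniformly on $E_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a triangle with sides $a,b,s$, opposite angles $\phi_1,\phi_2,\phi_3$, and height $\varrho$ over the side $s$. The weights $(\theta_1,\theta_2,\theta_3)=(1/q',1/r',1/p)$ sum to one. Set
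\begin{align}\label{eq:Psi}
\Psi=\prod_{i=1}^3(\sin\phi_i)^{\theta_i}=\varrho\,s^{1/p}a^{-1/q}b^{-1/r}.
\end{align}
The function $\log\Psi$ is strictly concave on the simplex of angles, with its critical point at $\tan\phi_i=\theta_i(\theta_1\theta_2\theta_3)^{-1/2}$. There $\sin^2\phi_1=\theta_1/((1-\theta_2)(1-\theta_3))$, and similarly for the other angles. Hence
$$
\max\Psi^2=\prod_i\theta_i^{\theta_i}(1-\theta_i)^{-(1-\theta_i)}=K(\lambda)^2.
$$
For $\lambda=1/2$, the maximizer has $\tan\phi_1=\tan\phi_2=\sqrt p$, that is, $a:b:s=1:1:s_*$.

Let $s=|x|$ and $s_0=|a^2-b^2|^{1/2}$. For $s_0<s<a+b$ the angles $\phi_1,\phi_2$ are acute, and $B_a\cap(x+B_b)$ consists of two caps inside a ball of radius $\varrho$. The cap of $B_a$ has volume $\omega_{n-1}\int_{a\cos\phi_2}^a(a^2-u^2)^{(n-1)/2}du\sim\omega_{n-1}\varrho^n\tan\phi_2/n$. Since $\omega_{n-1}/\omega_n\sim\sqrt{n/2\pi}$, we get
\begin{align}\label{eq:lens}
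k_{a,b}(x)\leq\omega_n\varrho^n,\qquad k_{a,b}(x)\sim\omega_n\varrho^n\,\frac{\tan\phi_1+\tan\phi_2}{\sqrt{2\pi n}},
\end{align}
the latter uniformly for $\phi_1,\phi_2$ in compact subsets of $(0,\pi/2)$.

For the first statement we may assume $a=1\geq b$. In polar coordinates,
\begin{align}\label{eq:polar}
\frac{\|k_{a,b}\|_p^p}{|B_a|^{p/q}|B_b|^{p/r}}=R+n\int_{s_0}^{1+b}\Big(\frac{k_{a,b}}{\omega_n\varrho^n}\Big)^p\Psi^{np}\,\frac{ds}s,
\end{align}
where $R$ comes from $|x|<s_0$. Since $k_{a,b}\leq\omega_nb^n$, the term $R$ is at most the value of $\Psi^{np}$ at a right triangle. Fix a small $\varepsilon>0$, and let $U$ be the set of $(b,s)$ with $|\log b|,|\log(s/s_*)|\leq\varepsilon$. By compactness of the simplex of angles, $\Psi\leq e^{-c}K(\lambda_n)$ outside $U$ for large $n$, with $c=c(\varepsilon)>0$. Also, $\varrho\leq b$ gives $\Psi^p\leq s$, so $\int\Psi^pds/s\leq2$. Thus $R$ and the part of the integral outside $U$ are exponentially smaller than $K(\lambda_n)^{np}$.

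For $a=b=1$ we have $p\log\Psi=\frac p2\log(1-s^2/4)+\log s$, whose second derivative in $\log s$ equals $-2(p+1)/p$ at $s_*$. On $U$ this derivative is therefore $-2(p+1)/p+O(\varepsilon)$. By \eqref{eq:lens} and comparison with a Gaussian integral, the contribution of $U$ is at most
$$
(1+O(\varepsilon)+o(1))\,n\Big(\frac{2p}{\pi n}\Big)^{p/2}\Big(\frac{\pi p}{n(p+1)}\Big)^{1/2}K(\lambda_n)^{np}.
$$
Letting $\varepsilon\to0$ proves the first statement. For $a=b=1$ and $\lambda=1/2$, Laplace's method applied to \eqref{eq:polar} gives the asymptotics of $\|k_{1,1}1_{E_n}\|_p$. Finally, $(1,1,s_*)$ is a critical point of $\log\Psi$. Changing $a,b$ by $O(1/n)$ thus changes $\log\Psi$ by $O(n^{-4/3})$ on $E_n$, and the last claim follows from \eqref{eq:Psi} and \eqref{eq:lens}.
\end{proof}

\begin{thm}\label{thm:forward}
Let $p>1$. Then $\alpha_n(p)<\alpha(p)$ for every $n\geq1$. As $n\to\infty$,
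$$
\frac1{\alpha_n(p)}=\frac1{\alpha(p)}+\frac{\log_2(\beta_pn)+o(1)}n,\qquad
\beta_p=\frac{\pi}{(2p)^{p'}}\Big(\frac p{p+1}\Big)^{3p'-1}\frac{\Gamma(2p'-1)^2}{\Gamma(p')^4}.
$$
In particular, $\alpha(p)$ is the smallest exponent for which \eqref{eq:epi} holds in all dimensions.
\end{thm}

\begin{proof}
The function $M$ is continuous, and a beta integral gives
$$
M(1/2)^{2p'}=\Big(\frac{p+1}p\Big)^{2p'-1}\frac{\Gamma(p')^2}{\Gamma(2p'-1)},\qquad\text{so that}\qquad
(\gamma_nM(1/2)^2)^{-2p'}=\beta_pn.
$$
By Riesz's inequality \cite[Theorem 3.7]{LL01} and duality, $\|f*g\|_p$ does not decrease when $f,g$ are replaced by their symmetric decreasing rearrangements. The level sets are then balls. For $\lambda=\lambda_n\to1/2$, Minkowski's inequality and Lemma \ref{lem:balls} give
$$
\|f*g\|_p\leq(1+o(1))\gamma_nK(\lambda_n)^n\int_0^\infty\mu_f^{1/q}dt\int_0^\infty\mu_g^{1/r}dt.
$$
By Lemma \ref{lem:level},
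\begin{align}\label{eq:delta}
2\delta_n(\lambda_n)\geq nD(\lambda_n)+\log(\beta_pn)+o(1).
\end{align}
Now let $\lambda=1/2$, and consider a finite sum $f=\sum_jw_j1_{B_{a_j}}$ with fixed $w_j>0$ and fixed $a_j^n=\xi_j$. The second part of Lemma \ref{lem:balls} gives $\|f*f\|_p\geq(1-o(1))\gamma_nK(1/2)^n(\int\mu_f^{1/q})^2$. The ratio $\int\mu_f^{1/q}/(\|f\|_1\|f\|_p)^{1/2}$ does not depend on $n$. It can be made arbitrarily close to $M(1/2)$, by approximating the extremal $\mu_f$ from below by step functions. So \eqref{eq:delta} is an equality for $\lambda_n=1/2$, and \eqref{eq:linear} yields the required upper bound on $1/\alpha_n(p)$.

For the lower bound, let $\lambda_n$ attain the infimum in \eqref{eq:linear} within $n^{-2}$. The upper bound and \eqref{eq:D} force $D(\lambda_n)/H(\lambda_n)\to1/\alpha(p)$, hence $\lambda_n\to1/2$. It remains to divide \eqref{eq:delta} by $nH(\lambda_n)$, and to use $D/H\geq1/\alpha(p)$ and $H\leq\log2$.

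Finally, fix $n$ and suppose that $\alpha_n(p)=\alpha(p)$. Then there are pairs $X_k,Y_k$, with densities $f_k,g_k$, which violate \eqref{eq:epi} with exponents $\tilde\alpha_k\uparrow\alpha(p)$. For
$$
\lambda_k=\frac{N_p^{\tilde\alpha_k}(X_k)}{N_p^{\tilde\alpha_k}(X_k)+N_p^{\tilde\alpha_k}(Y_k)},
$$
inequality \eqref{eq:D} gives $D(\lambda_k)/H(\lambda_k)<1/\tilde\alpha_k$, so $\lambda_k\to1/2$. After a common dilation, $\|f_k\|_p=1$, $\|g_k\|_p\to1$ and $\liminf\|f_k*g_k\|_p\geq K(1/2)^n$. We may assume that $f_k,g_k$ are symmetric decreasing. They are then bounded by $C\min(|x|^{-n},|x|^{-n/p})$, which lies in $L^q$ for $q'=2p'$. By Helly's selection theorem, a subsequence converges almost everywhere and in $L^q$. The limits $f,g$ have $L^1$ and $L^p$ norms at most one, and $\|f*g\|_p\geq K(1/2)^n$. Equality must hold in both Young's and H\"older's inequalities. So $f$ is both Gaussian and a multiple of an indicator function, a contradiction.
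\end{proof}

\begin{rmk}
For example, $2^{1/\alpha(2)}=27/16$ and $\beta_2=8\pi/243$. We do not obtain a closed formula for $\alpha_n(p)$ in a fixed dimension.
\end{rmk}

\section{Reverse R\'enyi EPI}\label{sec:reverse}

\subsection{The conjecture and the results}

A probability measure $\mu$ on $\R^n$ is $\kappa$-concave if
$$
\mu(\lambda E+(1-\lambda)F)\geq(\lambda\mu(E)^\kappa+(1-\lambda)\mu(F)^\kappa)^{1/\kappa}
$$
for $0<\lambda<1$ and compact sets $E,F$ of positive measure. These classes are stable under linear maps and grow as $\kappa$ decreases. All our random vectors have densities. By Borell's theorem \cite{Bor75}, the $\kappa$-concave densities are those of the form $e^{-W}$ when $\kappa=0$, and $W^{-n+1/\kappa}$ when $-\infty\leq\kappa<0$. Here $W$ is convex and may take the value $+\infty$. We call $Z$ symmetric if $-Z$ has the same law. In the range of parameters given in \cite{Li18}, the conjecture of \cite{BNT16,MMX17} is as follows.

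\begin{conj}\label{conj}
Let $p\in[0,\infty]$, $\kappa\in[-\infty,1/n]$, and let $Z$ be a symmetric $\kappa$-concave random vector in $\R^n$. Then $v\mapsto N_p^{1/2}(v\cdot Z)=e^{h_p(v\cdot Z)}$, extended by $0$ at the origin, is a norm (with infinite values allowed if $p=0$).
\end{conj}

Homogeneity is clear. Passing to $(u\cdot Z,v\cdot Z)$ shows that the conjecture is equivalent to \eqref{eq:rev} for symmetric $\kappa$-concave vectors in the plane.

\begin{thm}\label{thm:reverse}
Conjecture \ref{conj} is true in the following two cases:
\begin{enumerate}
\item[(a)] $\kappa\geq0$ and $0\leq p\leq\infty$;
\item[(b)] $\kappa\geq-1$ and $2\leq p\leq\infty$.
\end{enumerate}
\end{thm}

Neither bound on $\kappa$ can be lowered.

\begin{thm}\label{thm:counter}
Let $0<p<\infty$, $\bar p=\min(p,1)$ and $\kappa<-\bar p/(2-\bar p)$. Then \eqref{eq:rev} fails for some bounded symmetric $\kappa$-concave random vector in $\R^2$.
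\end{thm}

For $p=0$, the function in the conjecture is the width of the support \cite{Li18}. The case $p=\infty$ is the following known theorem, which we will also apply in dimension three.

\begin{thm}[Busemann's theorem for convex measures {\cite[Theorem 3.3]{CFPP15}}]\label{thm:busemann}
If $\psi$ is an even probability density on $\R^n$ and $\psi^{-1/n}$ is convex, then $w\mapsto|w|/\int_{w^\perp}\psi$ is a norm.
\end{thm}

From now on $0<p<\infty$. We express the second derivative of $e^{h_p(X+tY)}$ through the conditional mean and variance of $Y$ given $X$. A Hardy-type inequality reduces its non-negativity to a pointwise bound on a $2\times2$ matrix. That bound comes from Theorem \ref{thm:busemann} near the center, and from monotone transport in the tails.

\subsection{The second derivative}

We call a probability density $\rho$ on $\R^2$ \emph{regular} if it is proportional to $e^{-W}$ in case (a), or to $W^{-3}$ with $W>0$ in case (b), where $W$ is smooth, even and convex, and $W(z)-|z|^2$ is constant outside a compact set.

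\begin{lem}\label{lem:approx}
It suffices to prove \eqref{eq:rev} for regular densities.
\end{lem}

\begin{proof}
Let the density be $e^{-W}$ or $W^{-3}$, with $W$ even, convex and lower semicontinuous. Integrability implies $W(z)\geq a|z|+b$ with $a>0$, and with $b>0$ in case (b). Let $W_j$ be the convolution of the convex function
$$
\max\Big\{\inf_w\big(W(w)+j|z-w|\big),\ |z|^2-j\Big\}
$$
with a smooth even probability density supported in $\{|z|\leq j^{-2}\}$. For $j\geq a$ we have $W_j\geq a|z|+b$, and $W_j\to W$ pointwise. The corresponding regular densities therefore converge in $L^1$, and so do the densities of $X$, $Y$ and $X+Y$. The latter are uniformly bounded by $Ce^{-|s|/C}$ in case (a), and by $C(1+|s|)^{-2}$ in case (b). By dominated convergence, their entropies converge.
\end{proof}

Let $(X,Y)$ have a regular density $\rho$. Let $f_t$ be the density of $X+tY$, and put $f=f_0$ and $\N(t)=e^{h_p(X+tY)}$. Define
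$$
m(x)=\E(Y|X=x),\quad\sigma^2(x)=\mathrm{Var}(Y|X=x),\quad A=-\frac{f'}f,\quad B=-\frac{(f\sigma^2)'}f.
$$
These functions are smooth. The functions $f,\sigma^2$ are even, and $m,A,B$ are odd. Since $f$ is unimodal by Borell's theorem, $A\geq0$ on $(0,\infty)$.

For large $|x|$ and $|t|\leq1$, we have $m(x)=0$ and $f_t(x)=f(x/\sqrt{1+t^2})/\sqrt{1+t^2}$. There $f$ is a multiple of $e^{-x^2}$ or of $(x^2+\mathrm{const})^{-5/2}$. This justifies the differentiations and integrations by parts below.

\begin{lem}\label{lem:second}
We have
$$
\N''(0)=\frac{2p\,\N(0)}{\int_\R f^p}\ \max_{c\in\R}\int_0^\infty f^p\big(AB-(m'-c)^2\big)dx.
$$
\end{lem}

\begin{proof}
From $f_t(x)=\int\rho(x-ty,y)dy$ we get, at $t=0$,
\begin{align}\label{eq:ft}
\partial_tf_t=-(fm)',\qquad\partial_t^2f_t=(fm^2+f\sigma^2)''.
\end{align}
Note that $((fm)')^2-f'\,(fm^2+f\sigma^2)'=f^2(m'^2-AB)$. For $p\neq1$ and $I(t)=\int f_t^p$, integration by parts gives
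$$
I'(0)=(1-p)\int f^pm',\qquad I''(0)=p(1-p)\int f^p(AB-m'^2).
$$
Since $\N=I^{1/(1-p)}$,
$$
\frac{\N''(0)}{\N(0)}=\frac p{I(0)}\left(\int f^p(AB-m'^2)+\frac1{I(0)}\Big(\int f^pm'\Big)^2\right).
$$
For $p=1$, the first two derivatives of $h_1(X+tY)$ at $0$ are $\int fm'$ and $\int f(AB-m'^2)$, which leads to the same formula. The expression in parentheses is $\max_c\int_\R f^p(AB-(m'-c)^2)$, and the integrand is even.
\end{proof}

For $x>0$ and $\tau\in\R$, put
$$
\Delta(x)=m'(x)-\frac{m(x)}x,\qquad
\M_x(\tau)=\begin{pmatrix}xA(x)-\tau&x\Delta(x)\\x\Delta(x)&xB(x)\end{pmatrix}.
$$
We write $\M_x(\tau)\succeq0$ if this matrix is positive semidefinite. The property persists when $\tau$ decreases.

\begin{lem}\label{lem:hardy}
Let $\theta\geq1$. Let $L\geq0$ be a smooth function on $(0,\infty)$ with $L(0+)=0$, with $L'>0$ wherever $L>0$, and with $\lim_{x\to\infty}L(x)>1/p$. Suppose that for all $x>0$,
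\begin{align}\label{eq:hyp}
\M_x(\theta L(x))\succeq0\qquad\text{and}\qquad(xL)'\geq xA\,\big(1-p(1-1/\theta)L\big).
\end{align}
Then $\N''(0)\geq0$.
\end{lem}

\begin{proof}
The function $\varphi=pL-1$ has exactly one zero $x_0$, which is simple. Take $c=m(x_0)/x_0$ and $u=m/x-c$. Then $xu'=\Delta$ and $m'-c=u+\Delta$. Since $u(x_0)=0$, the functions $k=u/\varphi$ and $F=xf^pu^2/\varphi$ are smooth on $(0,\infty)$. Since $u$ is bounded, $F$ tends to zero at $0$ and at $\infty$. We have
$$
f^{-p}F'=(1-pxA)\varphi k^2+2k\Delta-pxL'k^2,
$$
and therefore
$$
AB-(m'-c)^2-f^{-p}F'=(AB-\Delta^2)-2pLk\Delta+pk^2\big((xL)'-xA+pL(xA-L)\big).
$$
The inequality $\det\M_x(\theta L)\geq0$ gives $AB-\Delta^2\geq\theta LB/x$. By the second condition in \eqref{eq:hyp}, the last bracket is at least $pL(xA-\theta L)/\theta$. So the right-hand side is at least
$$
\frac L\theta\Big(p^2k^2(xA-\theta L)-2p\theta k\Delta+\frac{\theta^2B}x\Big).
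$$
This is $L/\theta$ times the quadratic form of $\M_x(\theta L)$ at the vector $(pk,-\theta/x)$, so it is non-negative. Thus $\int_0^\infty f^p(AB-(m'-c)^2)\geq\int_0^\infty F'=0$, and Lemma \ref{lem:second} applies.
\end{proof}

\subsection{Two pointwise inequalities}

The first inequality comes from adding a uniform coordinate before applying Busemann's theorem. Its consequence $B\geq0$ is known: it expresses the convexity of floating surfaces, see Meyer and Reisner \cite{MR91} for symmetric convex bodies and Bobkov \cite{Bob10} for $\kappa\geq-1$. We need the whole Hessian.

\begin{lem}\label{lem:center}
Let $\zeta(x)=xf(x)/\int_0^xf$. In both cases (a) and (b), $\M_x(2-2\zeta(x))\succeq0$ for all $x>0$.
\end{lem}

\begin{proof}
Let $U$ be uniform on $[-1,1]$ and independent of $(X,Y)$. The density $\psi$ of $(X,Y,U)$ is even, and $\psi^{-1/3}$ is convex. Put $\Pi(x,t)=\int_0^xf_t$. For $w=(1,t,x)$ with $x>0$, the number $|w|^{-1}\int_{w^\perp}\psi$ is the density of $X+tY+xU$ at $0$, which equals $\Pi(x,t)/x$. By Theorem \ref{thm:busemann},
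$$
G(x,t)=\frac x{\Pi(x,t)}
$$
is convex on $(0,\infty)\times\R$.

Fix $x>0$, and let $\partial_1,\partial_2$ be the derivatives along the constant vectors $(1,0)$ and $(m(x),1)$. By \eqref{eq:ft} and parity, $\Pi_t=-fm$ and $\Pi_{tt}=(fm^2+f\sigma^2)'$ at $t=0$. Hence, at the point $(x,0)$,
$$
\partial_1\Pi=f,\quad\partial_2\Pi=0,\quad\partial_1^2\Pi=-fA,\quad\partial_1\partial_2\Pi=-fm',\quad\partial_2^2\Pi=-fB.
$$
It follows that
$$
\partial_1^2G=\frac f{\Pi^2}(xA-2+2\zeta),\qquad\partial_1\partial_2G=\frac f{\Pi^2}(xm'-m),\qquad\partial_2^2G=\frac f{\Pi^2}\,xB.
$$
So the Hessian of $G$ in this basis is $f\,\Pi^{-2}\M_x(2-2\zeta)$.
\end{proof}

For the second inequality, we compare the conditional laws at $x$ and at $0$. The computation is a weighted version of the standard transport argument for convex potentials, as in \cite{CE02}.

\begin{lem}\label{lem:tail}
In case (a), let $V(x)=\log(f(0)/f(x))$. If $x>0$ and $V(x)\geq3/2$, then $\M_x(V(x))\succeq0$.
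\end{lem}

\begin{proof}
Fix $x$. Unless indicated otherwise, $V,m,\sigma,A,B$ are evaluated at $x$, and $W$ and its derivatives at $(x,y)$. We regard $y$ as a random variable with density $\rho(x,y)/f(x)$. Let $T=T(y)$ be the increasing map which sends this density to $\rho(0,\cdot)/f(0)$. Then $W(0,T)=W-V+\log T'$. Convexity of $W$ gives $W(0,T)\geq W-xW_x+(T-y)W_y$. Since $\log T'\leq T'-1$,
\begin{align}\label{eq:transport}
xW_x\geq V+(T-y)W_y-(T'-1).
\end{align}
Differentiating $f$, $fm$ and $fm^2+f\sigma^2$ under the integral sign, we find
$$
\E W_x=A,\qquad\E(y-m)W_x=-m',\qquad\E(y-m)^2W_x=B.
$$
Let $a,b\in\R$ and $\ell(y)=a-b(y-m)$. Both conditional densities are multiples of $e^{-y^2}$ for large $|y|$, so $T-y$ is bounded. Integration by parts and $\E T=0$ give
$$
\E\,\ell^2\big((T-y)W_y-(T'-1)\big)=\E(\ell^2)'(T-y)=2abm+2b^2(C-\sigma^2),
$$
where $C=\mathrm{Cov}(y,T)$. Multiplying \eqref{eq:transport} by $\ell^2$ and taking expectations, we obtain
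\begin{align}\label{eq:form}
a^2(xA-V)+2ab\,x\Delta+b^2xB\geq b^2\big((V-2)\sigma^2+2C\big).
\end{align}

It remains to bound $C$ from below. Let $Q$ and $Q_0$ be the quantile functions of $y$ and $T$, and put $\Lambda(s)=\int_s^1Q_0$. Then $C=\int_0^1QQ_0=\int_0^1\Lambda Q'$. We claim that
$$
\Lambda(s)\geq2s(1-s)\,\E|T|.
$$
By symmetry it suffices to consider $[1/2,1]$, where $Q_0$ is convex because $T$ is symmetric and unimodal. The difference of the two sides vanishes at $1/2$ and at $1$. Its derivative is concave and vanishes at $1/2$, so once negative it stays negative. This proves the claim.

If $\tilde y$ is an independent copy of $y$, then $\E|y-\tilde y|=2\int_0^1s(1-s)Q'(s)ds$. A symmetric log-concave variable $\xi$ satisfies $\E\xi^2\leq2(\E|\xi|)^2$, see \cite{Bor73}. Applying this to $T$ and to $y-\tilde y$ gives
$$
C\geq\E|T|\cdot\E|y-\tilde y|\geq\sigma(0)\,\sigma/\sqrt2.
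$$
By Lemma \ref{lem:center}, $B\geq0$ on $(0,\infty)$. So $f\sigma^2$ is non-increasing there, and $\sigma(0)\geq e^{-V/2}\sigma$. The right-hand side of \eqref{eq:form} is thus at least $b^2\sigma^2(V-2+\sqrt2e^{-V/2})$. This is clearly non-negative for $V\geq2$. For $3/2\leq V\leq2$ it is non-negative because $\sqrt2/e>1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reverse}]
By Lemma \ref{lem:approx}, we may assume that $(X,Y)$ has a regular density. A positive $1$-homogeneous function on $\R^2$, smooth away from $0$, is convex if its second derivative at each unit vector, in the orthogonal direction, is non-negative. Rotations preserve regularity, so it suffices to prove $\N''(0)\geq0$. We use Lemma \ref{lem:hardy}.

(a) Take $\theta=1$ and
$$
L(x)=V(x)-\frac1x\int_0^xV(s)ds.
$$
Then $(xL)'=xA$, which is the second condition in \eqref{eq:hyp}. Since $V$ is even and convex with $V(0)=0$, we have $V/2\leq L\leq V$ and $L\leq xA/2$. Hence $L(0+)=0$, $L(\infty)=\infty$ and $xL'=xA-L\geq L$.

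We check that $\M_x(L)\succeq0$. If $L(x)\geq3/2$, this follows from Lemma \ref{lem:tail}, since $V\geq L$. Suppose that $L(x)\leq3/2$. Jensen's inequality gives
$$
\frac1{\zeta(x)}=\frac1x\int_0^xe^{V(x)-V(s)}ds\geq e^{L(x)}.
$$
Therefore $2-2\zeta\geq2(1-e^{-L})\geq L$, where the last step uses concavity and $e^{-3/2}<1/4$. Now Lemma \ref{lem:center} applies.

(b) Take $\theta=2$ and $L=1-\zeta$. Since $f$ is non-increasing on $(0,\infty)$, we have $L\geq0$. Also $L(0+)=0$ and $L(\infty)=1>1/p$. Lemma \ref{lem:center} says that $\M_x(2L)\succeq0$, and in particular $xA\geq2L$. Differentiation gives $xL'=\zeta(xA-L)\geq\zeta L$. Finally, since $p\geq2$,
$$
(xL)'=L^2+xA(1-L)\geq xA(1-pL/2).
$$
So Lemma \ref{lem:hardy} applies in this case as well.
\end{proof}

\subsection{Counterexamples}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By the assumption on $\kappa$, there is $\nu$ with $1<\nu\bar p<2$ and $-1/(\nu-1)\geq\kappa$. For small $\varepsilon>0$, put
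$$
\rho(x,y)=\frac\nu2(1+|y|)^{-\nu-1}\,1_{\{|x|\leq1,\ |x-\varepsilon y|\leq1\}}.
$$
Its mass $\mu$ tends to $2$ as $\varepsilon\to0$. A vector $(X,Y)$ with density $\rho/\mu$ is bounded, symmetric and $(-1/(\nu-1))$-concave. With $\N(t)=e^{h_p(X+tY)}$, we will show that
\begin{align}\label{eq:violate}
\N(0)-2\N(\varepsilon)+\N(2\varepsilon)<0.
\end{align}
This means that $(X,X+2\varepsilon Y)$ violates \eqref{eq:rev}. All constants below depend only on $p$ and $\nu$.

Let $S(b)=\frac12(1+b)^{-\nu}$. For $t\geq0$ and $r=t+\varepsilon$, the even function $g_t(s)=\int\rho(s-ty,y)dy$ is given by
$$
g_t(s)=\begin{cases}1-S\big(\frac{1-s}r\big)-S\big(\frac{1+s}r\big),&0\leq s<1,\\[3pt]
\big(S\big(\frac{s-1}t\big)-S\big(\frac{s+1}r\big)\big)_+,&s>1,\end{cases}
$$
where the second line is $0$ if $t=0$. Let $\Phi(u)=(u^p-u)/(1-p)$, or $\Phi(u)=-u\log u$ if $p=1$. This function is concave on $[0,1]$, with $\Phi(0)=\Phi(1)=0$ and $\Phi'(1)=-1$. We have $J(t):=\int\Phi(g_t)=J_1(t+\varepsilon)+J_2(t)$, where
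\begin{align*}
J_1(r)&=2r\int_0^{1/r}\Phi\big(1-S(b)-S(2/r-b)\big)db,\\
J_2(t)&=2t\int_0^{2/\varepsilon}\Phi\Big(S(b)-S\Big(\frac{2+tb}{t+\varepsilon}\Big)\Big)db.
\end{align*}
Since $\nu\bar p>1$, we have $J(t)=O(\varepsilon)$ for $0\leq t\leq2\varepsilon$. Now $\N=\mu(1+(1-p)J/\mu)^{1/(1-p)}$, or $\N=\mu e^{J/\mu}$ if $p=1$. In both cases
\begin{align}\label{eq:NJ}
\N(t)=\mu+J(t)+O(\varepsilon^2),\qquad0\leq t\leq2\varepsilon.
\end{align}

The integrand of $J_1$ equals $\Phi(1-S(b))+S(2/r-b)(1+O(S(b)))$, and $\Phi(1-S)=S+O(S^2)$. With $a=\int_0^\infty\Phi(1-S)$, this gives
$$
J_1(r)=2r\Big(a-\int_{2/r}^\infty S+O(r^\nu)\Big)=2ar-\frac{2^{1-\nu}}{\nu-1}r^\nu+O(r^{\nu+1}).
$$
As $\nu>1$, it follows that $J_1(\varepsilon)-2J_1(2\varepsilon)+J_1(3\varepsilon)<0$ for small $\varepsilon$.

For $0\leq b\leq2/\varepsilon$, put $b_j=(2/\varepsilon+jb)/(j+1)$, so that $b\leq b_2\leq b_1$. By concavity of $\Phi$,
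\begin{align*}
J_2(0)-2J_2(\varepsilon)+J_2(2\varepsilon)
&=4\varepsilon\int_0^{2/\varepsilon}\big[\Phi(S(b)-S(b_2))-\Phi(S(b)-S(b_1))\big]db\\
&\leq-4\varepsilon\int_0^{2/\varepsilon}\Phi'(S(b))\,\big(S(b_2)-S(b_1)\big)db.
\end{align*}
The factor $S(b_2)-S(b_1)$ lies in $[0,C\varepsilon^\nu]$, and it is at least $c\varepsilon^\nu$ for $b\leq1/\varepsilon$. Moreover $\Phi'\geq-1$, and $\Phi'(S(b))\geq cb^{\nu(1-\bar p)}$ for $b$ larger than a constant. So the last expression is at most $C\varepsilon^{\nu+1}-c\varepsilon^{\nu\bar p}$, with new constants $C,c>0$. Since $\nu\bar p<2<\nu+1$, \eqref{eq:violate} follows from \eqref{eq:NJ}.
\end{proof}

\begin{rmk}
The two theorems decide Conjecture \ref{conj} for every pair $(p,\kappa)$ except those with $-1\leq\kappa<0$ and $2|\kappa|/(1+|\kappa|)\leq p<2$. We do not know the exact boundary in that region.
\end{rmk}

\section{Convexity of $p$-th cross-section bodies}\label{sec:bodies}

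For a convex body $K\subset\R^n$ and $p>-1$, Gardner and Giannopoulos \cite{GG99} defined the star body $C_pK$ by the radial function
$$
\rho_{C_pK}(v)=\left(\frac1{|K|}\int_K|K\cap(x+v^\perp)|^pdx\right)^{1/p},\qquad|v|=1,
$$
with the geometric mean for $p=0$. They showed that $C_pK$ need not be convex when $p$ is large, so symmetry cannot be dropped from Theorem \ref{thm:reverse}. Li \cite{Li18} extended the definition to the density $f$ of a random vector $Z$, and observed that
$$
\rho_{C_p(f)}(v):=\left(\int_{\R^n}\Big(\int_{x+v^\perp}f\Big)^pf(x)dx\right)^{1/p}=e^{-h_{p+1}(v\cdot Z)}.
$$
Indeed, the inner integral is the density of $v\cdot Z$ at $v\cdot x$. Since $C_pK=|K|\,C_p(1_K/|K|)$, Theorems \ref{thm:reverse} and \ref{thm:counter} give the following.

\begin{cor}
If $K$ is a symmetric convex body, then $C_pK$ is convex for every $p>-1$. More generally, so is $C_p(f)$ for every even log-concave density $f$. For $1\leq p<\infty$, the bodies $C_p(f)$ are convex for all even $\kappa$-concave densities in all dimensions if and only if $\kappa\geq-1$.
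\end{cor}

\end{document}
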